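\documentclass[reqno,oneside,11pt]{amsart}

\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exple}[thm]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\dir}{dir}

\begin{document}

\title[Non-standard automorphisms of the affine Cremona group]
{Non-standard automorphisms of the affine Cremona group in dimension at least three}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $G$ be the group of polynomial automorphisms of the affine $n$-space over a
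field of characteristic zero. For the complex plane, every automorphism of the
abstract group $G$ is known to be inner up to a field automorphism. We prove that
this fails in every dimension $n\geq 3$. The automorphisms that we construct fix
all tame elements, and they restrict to a conjugation on each algebraic subgroup.
\end{abstract}

\maketitle

\section*{Introduction}

Let $k$ be a field of characteristic zero and let $G$ be the group of polynomial
automorphisms of $\A^n_k$, also called the affine Cremona group. The abstract group
$G$ has two obvious kinds of automorphisms: the conjugations, and the automorphisms
of $k$ acting on the coefficients. We call their compositions \textbf{standard}.
The question treated here is whether $G$ has any other automorphism.

For $n=2$ and $k=\C$, D\'eserti \cite{De} proved that it does not. In higher
dimension the best result is due to Kraft and Stampfli \cite{KS}. Recall that the
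\textbf{tame} subgroup is generated by the affine and the elementary automorphisms.
They show that, for $k$ algebraically closed, any automorphism of $G$ agrees with a
standard one on the tame subgroup. It remains then to decide whether an automorphism
that fixes all tame elements is the identity. Several results point in that
direction. For $n=3$ and $k=\C$, Stampfli \cite{St} proved that such an automorphism
also fixes a family of non-tame elements, including the one of Nagata. Belov-Kanel
and Yu \cite{BY} proved that the automorphisms of $G$ as an ind-group are inner, and
Urech and Zimmermann \cite{UZ} that the automorphisms which are homeomorphisms are
standard. To our knowledge, the question without any continuity assumption was open
for each $n\geq 3$.

We settle it in all these dimensions.

\begin{thm}\label{thm1}
If $n\geq 3$, there exists an automorphism $\theta\neq\id$ of the group $G$ which
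fixes every tame element. Such an automorphism is not standard.
\end{thm}

The second result says that there are as many of these automorphisms as the
cardinality of $G$ allows, and that no single algebraic subgroup distinguishes them
from inner ones. We denote by $k^k$ the additive group of all maps from $k$ to $k$.

\begin{thm}\label{thm2}
If $n\geq 3$, there exists an injective homomorphism $k^k\to\Aut(G)$,
$\mu\mapsto\theta_\mu$, with the following properties.
\begin{enumerate}
\item Each $\theta_\mu$ fixes every tame element and preserves the Jacobian
determinant.
\item On any subgroup of bounded degree, and so on any algebraic subgroup,
$\theta_\mu$ agrees with the conjugation by some element of $G$.
\item If $\mu\neq 0$, then $\theta_\mu$ moves some unipotent element, and it does
not agree with any standard automorphism on the subgroup of elements of Jacobian
determinant $1$.
\end{enumerate}
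In particular, the standard automorphisms have index $2^{|k|}$ in $\Aut(G)$.
\end{thm}

The construction is explicit, as the next example shows. Its verification is given
in the annex.

\begin{exple}\label{exple:intro}
In $k[x,y,z]$, consider the polynomials
\[
P=z(z-1)(z-2)(z-4),\qquad u=Px+y^4+y^2+y,\qquad v=zy-u^{25},
\]
and the derivation
$D_v=\frac{\partial v}{\partial y}\frac{\partial}{\partial x}
-\frac{\partial v}{\partial x}\frac{\partial}{\partial y}$,
which is locally nilpotent. There is an automorphism of $G$ that fixes every tame
element and sends $\exp(vD_v)$ to $\exp((v+zP)D_v)$.
\end{exple}

One step of our proof parallels an idea of Furter and Lamy \cite{FL} about the Bass--Serre tree
of $\Aut(\C^2)$. They color the paths of this tree by polynomials, and they observe
that a polynomial without affine symmetries makes a path rigid: the only
automorphisms that fix a general path of four edges, centered at the vertex of the
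triangular group, are translations. Moreover these translations fix a whole ball
around the center \cite[\S\S 1.1 and 1.6]{FL}. They use this to control how the
geodesics of conjugate elements overlap, and they obtain normal subgroups by small
cancellation. We use a similar rigidity to obtain automorphisms. We attach to a pair
of general polynomials a fibration of $\A^n$ by affine lines, and we control the
relative position of its images under $G$. These images turn out to be the vertices
of one type in a bipartite tree. As the polynomials are general, the translations
along the fibers are central in the stabilizer of the vertex. One can then move the
branches at each such vertex by translations that depend on the color of the branch,
and this defines $\theta_\mu$.

Some other ingredients have a known origin. The fibration is a variant of the one
behind the example of Nagata \cite{Na}. The estimate \eqref{eq:parachute} below is
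the elementary step in the degree inequality of Shestakov and Umirbaev \cite{SU}, see
also \cite{Ve}; their theory of reductions is not used. The passage from
Lemma~\ref{lem:cross} to a tree follows the pattern of the structure trees of Dunwoody
\cite{Du} and of the projection complexes of \cite{BBF,BBFS}. Twisting along the edges
of a tree is a classical way to produce automorphisms, see for instance \cite{Le}.
The step that makes all this available in dimension $n\geq 3$ is
Proposition~\ref{prop:roots}. Everything is proved below, except for the fixed point
theorem for groups with a bounded orbit on a tree.

The analogous question for the group of birational transformations of
$\mathbb{P}^n_\C$ was answered by Zikas \cite{Zi} for $n=3$, and by Blanc, Schneider
and Yasinsky \cite{BSY} for $n\geq 4$. Their non-standard automorphisms come from the
Sarkisov program, which plays no role here.

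Section~\ref{sec:fibration} contains the computations about one fibration, and
Section~\ref{sec:tree} the construction of the tree. The two theorems are proved in
Sections~\ref{sec:proof1} and~\ref{sec:proof2}. Section~\ref{sec:remaining} lists
what the method does not cover. The annex provides general polynomials and treats
Example~\ref{exple:intro}.

\section{A general fibration}\label{sec:fibration}

\subsection{Generalities}\label{generalities}

From now on $n\geq 3$ and $m=n-2$. We set
\[
A=k[z_1,\dots,z_m],\qquad K=k(z_1,\dots,z_m),\qquad R=A[x,y].
\]
When the variables play the same role we call them $x_1,\dots,x_n$. We identify $G$
with the group of automorphisms of the $k$-algebra $R$, by $f\mapsto (f^*)^{-1}$.
The standard automorphisms of $G$ are then the conjugations by ring automorphisms
of $R$.

The \textbf{components} of $c\in G$ are the polynomials $c(x_i)$, and $\deg c$ is the
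maximum of their total degrees. The tame subgroup is generated by the elements of
degree $1$ and by the \textbf{elementary} ones, which add to $x_1$ a polynomial in
$x_2,\dots,x_n$ and fix the other variables. An element is \textbf{unipotent} if it
is the exponential of a locally nilpotent derivation. It then has Jacobian
determinant $1$. We write $\Jac(F_1,\dots,F_n)$ for the Jacobian determinant of $n$
polynomials with respect to $(z_1,\dots,z_m,x,y)$.

We say that a finite subset of $k$ is \textbf{rigid} if the identity is the only
affine bijection of $k$ that preserves it.

\begin{defi}\label{def:general}
Two polynomials
\[
P=\prod_{i=1}^m\ \prod_{\lambda\in S_i}(z_i-\lambda),\qquad Q=y^4+q_2y^2+q_1y
\]
form a \textbf{general} pair if the sets $S_i\subset k$ are rigid, if
$4\leq |S_1|<\dots<|S_m|$, and if $q_1,q_2\in k^*$.
\end{defi}

General pairs exist by Lemma~\ref{lem:rigid} in the annex. We fix one, and we set
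\[
u=Px+Q(y),\qquad B=A[u],\qquad
D=P\frac{\partial}{\partial y}-Q'(y)\frac{\partial}{\partial x}.
\]
We have $R\subset K[x,y]=K[u,y]$. The derivation $D$ kills $B$ and sends $y$ to $P$,
so it is locally nilpotent. For $F\in R$, we denote by $\nu(F)$ the degree in $y$ of
$F$ \emph{as an element of $K[u,y]$}. Thus $\nu(y)=1$ and $\nu(x)=4$. We set
$R_j=\{F\in R;\ \nu(F)\leq j\}$.

\begin{lem}\label{lem:basis}
\
\begin{enumerate}
\item The $B$-module $R_j$ is free, with basis the monomials $y^ax^b$ such that
$a\leq 3$ and $a+4b\leq j$. In particular $R_0=B$.
\item If $\nu(F)=j\geq 0$, then $D^jF$ is a nonzero element of
$P^{\,j-\lfloor j/4\rfloor}B$.
\item A subalgebra of $R$ of transcendence degree $n-1$ which contains $B$ is equal
to $B$.
\item Every $c\in G$ has a component $F$ with $\nu(F)\geq 4$.
\end{enumerate}
\end{lem}

\begin{proof}
The relation $Q(y)+Px-u=0$ is monic of degree $4$ in $y$ over $B[x]$, so the
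monomials $y^ax^b$ with $a\leq 3$ generate $R$ over $B$. In $K[u][y]$, the leading
term of $y^ax^b$ is $(-P)^{-b}y^{a+4b}$. The exponents $a+4b$ are pairwise distinct,
and this gives (1). If $\nu(F)=j=a+4b$, the leading coefficient of $F$ lies in
$P^{-b}B$, and $D^jF$ is $j!P^j$ times this coefficient, whence (2). An element with
$\nu\geq 1$ is transcendental over $B$, whence (3). Finally $R_3\subset B[y]$, and
$x\notin B[y]$ since its leading coefficient is $-1/P$. So $R_3$ does not generate
the algebra $R$, which gives (4).
\end{proof}

For $t\in k$, the \textbf{translation} $\zeta^t=\exp(tD)$ fixes $B$ pointwise and
sends $y$ to $y+tP$. If $t\neq 0$, its ring of invariants is $R_0=B$.

\subsection{The stabilizer}

Let $H=\{h\in G;\ h(B)=B\}$. The next lemma plays the part of the computation of the
stabilizer of a general path in \cite[\S 1.6]{FL}.

\begin{lem}\label{lem:stab}
Every $h\in H$ preserves $\nu$, fixes $A$ pointwise, and satisfies
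\[
h(u)=u+r,\qquad h(y)=y+b,\qquad\text{with } r\in A,\ b\in B.
\]
In particular $h$ commutes with $D$.
\end{lem}

\begin{proof}
Let $L=K(u)$ be the fraction field of $B$. The localization of $R$ at
$B\setminus\{0\}$ is $L[y]$, and $h$ extends to an automorphism of this ring with
$h(L)=L$. Hence $h$ preserves the degree in $y$, that is, $\nu$. By
Lemma~\ref{lem:basis}(1), the $B$-modules $R_1/R_0$ and $R_4/R_3$ are free of rank
one, generated by $y$ and by $x$. Since $B^*=k^*$, we get
\[
h(y)=\beta y+b,\qquad h(x)\equiv\varepsilon x \pmod{R_3},\qquad
\beta,\varepsilon\in k^*,\ b\in B.
\]
Applying $h$ to the congruence $y^4\equiv -Px \pmod{R_3}$, we find
$\beta^4P=\varepsilon h(P)$.

So $h$ permutes the irreducible factors of $P$ up to scalars. For each $i$ we thus
have $h(z_i)=\alpha_iz_{i'}+\gamma_i$, for some index $i'$ and some
$\alpha_i\in k^*$, $\gamma_i\in k$, and the map
$\lambda\mapsto(\lambda-\gamma_i)/\alpha_i$ sends $S_i$ into $S_{i'}$. The map
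$i\mapsto i'$ is a permutation, and $i'\geq i$ by comparison of cardinalities, so
$i'=i$. As $S_i$ is rigid, $h(z_i)=z_i$.

Now $h$ induces an $A$-automorphism of $A[u]$, so $h(u)=\alpha u+r$ with
$\alpha\in k^*$ and $r\in A$. In the equality $Ph(x)+Q(h(y))=\alpha u+r$, let us give
to $z_1$ a value in $S_1$, and indicate this by a bar. Then $P$ becomes $0$ and $u$
becomes $Q(y)$, so that
\[
Q\bigl(\beta y+\bar b(Q(y))\bigr)=\alpha Q(y)+\bar r
\qquad\text{in } k[z_2,\dots,z_m][y].
\]
The right-hand side has degree $4$ in $y$, hence $\bar b$ does not depend on $u$. The
coefficient of $y^3$ then gives $\bar b=0$. Since $q_1q_2\neq 0$, the coefficients of
$y^2$ and $y$ give $\beta^2=\alpha=\beta$. Therefore $\alpha=\beta=1$. Finally, the
$K$-derivations $D$ and $h^{-1}Dh$ of $K[u,y]$ agree on $u$ and on $y$.
\end{proof}

\subsection{Admissible degrees}

\begin{defi}
An \textbf{admissible degree} is a map $\delta\colon R\setminus\{0\}\to\N$, extended
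by $\delta(0)=-\infty$, which satisfies
\begin{gather}
\delta(FF')=\delta(F)+\delta(F'),\qquad
\delta(F+F')\leq\max\{\delta(F),\delta(F')\},\notag\\
\delta\bigl(\Jac(F_1,\dots,F_n)\bigr)\leq\delta(F_1)+\dots+\delta(F_n).
\label{eq:jac}
\end{gather}
It is \textbf{nontrivial} on a subring if it takes a positive value there.
\end{defi}

Here $0\in\N$, and $\delta$ necessarily vanishes on $k^*$. If $\delta$ is admissible
and $g\in G$, then $\delta\circ g$ is admissible, by the chain rule and because the
Jacobian determinant of $g$ is a nonzero constant.

\begin{exple}\label{exple:degrees}
The total degree and the degree in $x_1$ are admissible, since partial derivatives do
not increase them.

Let now $f_1,f_2$ be such that $K[f_1,f_2]=K[x,y]$. Give nonnegative integer weights
to $f_1$ and $f_2$, and weight $0$ to $K^*$. The resulting weighted degree restricts
to an admissible degree on $R$. Indeed, the partial derivatives with respect to
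$(z_1,\dots,z_m,f_1,f_2)$ do not increase it, and the Jacobian determinant in these
variables differs from $\Jac$ by the factor $\Jac(z_1,\dots,z_m,f_1,f_2)\in K^*$. In
particular $\nu$ is admissible.
\end{exple}

\begin{defi}
Let $\delta$ be an admissible degree which is nontrivial on $B$. A polynomial $F$ is
\textbf{small} for $\delta$ if $F\in R\setminus B$ and $\delta(F)\leq\nu(F)$.
\end{defi}

\begin{lem}\label{lem:e}
Let $\delta$ be admissible and nontrivial on $B$, and assume that some polynomial is
small for $\delta$. Then there exists an integer $e\geq 1$ such that:
\begin{enumerate}
\item $\delta(DF)\leq\delta(F)+e$ for all $F\in R$;
\item $\delta(b)\geq\frac e2\deg_u b$ for all nonzero $b\in B$.
\end{enumerate}
\end{lem}

\begin{proof}
Set $\sigma=\delta(z_1)+\dots+\delta(z_m)$. For $b\in B=A[u]$, let $b_u$ be the
derivative of $b$ with respect to $u$. For any $F\in R$ we have
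$\Jac(z_1,\dots,z_m,b,F)=b_u\,DF$, so \eqref{eq:jac} gives
\begin{equation}\label{eq:parachute}
\delta(b_u)+\delta(DF)\leq\sigma+\delta(b)+\delta(F).
\end{equation}
For $b=u$, this reads $\delta(DF)\leq\delta(F)+\sigma+\delta(u)$.

\underline{First case: $\sigma=0$.} Then $\delta$ vanishes on $A\setminus\{0\}$, so
$\delta(u)\geq 1$ and $\delta(b)=\delta(u)\deg_ub$. We take $e=\delta(u)$.

\underline{Second case: $\sigma\geq 1$.} The integers $\delta(DF)-\delta(F)$, for
$F\in R\setminus B$, are bounded above. Let $e$ be their maximum, so that (1) holds.
For $\lambda\in k$ we have $\delta(z_i-\lambda)=\delta(z_i)$, and so
$\delta(P)\geq 4\sigma$. Let $F_0$ be small and let $j=\nu(F_0)\geq 1$. By
Lemma~\ref{lem:basis}(2),
\[
j+je\ \geq\ \delta(F_0)+je\ \geq\ \delta(D^jF_0)\ \geq\ \tfrac{3j}{4}\,\delta(P)
\ \geq\ 3j\sigma .
\]
Hence $e\geq 3\sigma-1\geq 2\sigma$. We now apply \eqref{eq:parachute} to a polynomial
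$F$ that realizes the maximum $e$. We obtain
\[
\delta(b)\geq\delta(b_u)+e-\sigma\geq\delta(b_u)+\tfrac e2 .
\]
As the characteristic is zero and $\delta\geq 0$ on $A\setminus\{0\}$, assertion (2)
follows by induction on $\deg_ub$.
\end{proof}

\subsection{Directions}

Let $\Omega$ be an algebraic closure of the complete field $K((1/u))$. The degree in
$u$ is the opposite of a valuation on $K((1/u))$, so it has a unique extension to
$\Omega$, still denoted by $\deg_u$. We call \textbf{discs} the equivalence classes of
the relation $\deg_u(\rho-\rho')\leq 24$ on $\Omega$. The discs that meet $K[u]$ are
indexed by the set
\[
\Sigma=K[u]\,/\,\{w\in K[u];\ \deg_uw\leq 24\},
\]
whose elements we call \textbf{directions}. We denote a polynomial $w\in K[u]$ and its
class in $\Sigma$ by the same letter.

A polynomial $F\in R\setminus B$, seen in $K[u][y]$, has $\nu(F)$ \textbf{roots} in
$\Omega$. We always count them with multiplicity.

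\begin{defi}
We say that $F$ \textbf{has direction} $w\in\Sigma$ if more than two thirds of its
roots lie in the disc of $w$.
\end{defi}

Let $h\in H$, with $r$ and $b$ as in Lemma~\ref{lem:stab}. The formula
\begin{equation}\label{eq:action}
h\cdot w=w(u+r)-b,\qquad\text{that is,}\qquad y-h\cdot w=h(y-w),
\end{equation}
defines an action of $H$ on $\Sigma$. The substitution $u\mapsto u+r$ extends to an
automorphism $\tilde h$ of $\Omega$ that preserves $\deg_u$. The roots of $h(F)$ are
the elements $\tilde h(\rho)-b$, where $\rho$ runs over the roots of $F$. Therefore,
if $F$ has direction $w$, then $h(F)$ has direction $h\cdot w$.

\begin{prop}\label{prop:roots}
Let $\delta$ be an admissible degree which is nontrivial on $B$. Then every
polynomial that is small for $\delta$ has a direction, and this direction is the same
for all of them.
\end{prop}

\begin{proof}
Let $F$ be small, let $j=\nu(F)$, and let $e$ be given by Lemma~\ref{lem:e}. We write
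$F=a\prod_{i=1}^j(y-\rho_i)$, with $a\in K[u]\setminus\{0\}$.

\underline{Step 1.} We claim that
\begin{equation}\label{eq:pairs}
\sum_{1\leq i,l\leq j}\max\{0,\deg_u(\rho_i-\rho_l)\}\ \leq\ 8j^2 .
\end{equation}
With new variables $S$ and $T$, consider
\[
f(S)=\sum_{l=0}^j\frac{D^lF}{l!}\,S^l=a\prod_{i=1}^j(y+PS-\rho_i)\ \in R[S],
\]
and the resultant $\Phi(T)=\Res_S\bigl(f(S),f(S+T)\bigr)\in R[T]$. Its expression in
terms of the roots is
\begin{equation}\label{eq:res}
\Phi(T)=(aP^j)^{2j}\prod_{1\leq i,l\leq j}\Bigl(T+\frac{\rho_i-\rho_l}{P}\Bigr).
\end{equation}
So the coefficients of $\Phi$, as elements of $K[u][y]$, do not involve $y$. They lie
in $R_0=B$.

On the other hand, $\Phi$ is a Sylvester determinant of size $2j$. Each of its
coefficients is therefore a $\Q$-linear combination of products of $2j$ factors
$D^lF$, with $l\leq j$. By Lemma~\ref{lem:e}(1), such a factor satisfies
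$\delta(D^lF)\leq j+je\leq 2je$. Thus each coefficient $b$ of $\Phi$ satisfies
$\delta(b)\leq 4j^2e$, and Lemma~\ref{lem:e}(2) gives $\deg_ub\leq 8j^2$.

By Gauss's lemma, the maximum of $\deg_u$ over the coefficients is additive on
products in $\Omega[T]$. Since $\deg_uP=0$ and $\deg_ua\geq 0$, the claim follows from
\eqref{eq:res}.

\underline{Step 2.} We show that $F$ has a direction. Suppose that each disc contains
at most $2j/3$ roots. Then at least $j^2/3$ ordered pairs $(i,l)$ satisfy
$\deg_u(\rho_i-\rho_l)>24$, which contradicts \eqref{eq:pairs}. So some disc contains
more than $2j/3$ roots. This disc is unique, hence invariant under the Galois group of
$\Omega$ over $K((1/u))$. The mean of the roots that it contains belongs both to the
disc and to $K((1/u))$. The polynomial part of this mean is an element of $K[u]$ in
the same disc.

\underline{Step 3.} Let $F'$ be another small polynomial, with $\nu(F')=j'$. The
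product $F''=F^{j'}(F')^{j}$ is small, because $\delta(F'')\leq 2jj'=\nu(F'')$. Half
of its roots come from $F$, and half from $F'$. If $F$ and $F'$ had different
directions, each disc would contain less than a third of the roots of $F$, or less than
a third of the roots of $F'$. It would then contain a proportion less than
$\frac12+\frac16=\frac23$ of the roots of $F''$. This contradicts Step 2 applied
to $F''$.
\end{proof}

\section{The tree}\label{sec:tree}

\subsection{Relative position of two fibrations}

We call \textbf{fibration} any subring $W=g(B)$ with $g\in G$. By
Lemma~\ref{lem:stab}, the admissible degree $\nu_W=\nu\circ g^{-1}$ and the
derivation $D_W=gDg^{-1}$ depend only on $W$. A \textbf{direction at $W$} is a pair
$(g,w)\in G\times\Sigma$ with $g(B)=W$, where we identify $(gh,w)$ and $(g,h\cdot w)$
for $h\in H$. A polynomial $F$ has direction $(g,w)$ at $W$ if $g^{-1}(F)$ has
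direction $w$. The directions at $B$ are thus the elements of $\Sigma$.

Lemma~\ref{lem:basis} and Proposition~\ref{prop:roots} carry over to $W$. So, if
$\delta$ is admissible and nontrivial on $W$, all the polynomials
$F\in R\setminus W$ with $\delta(F)\leq\nu_W(F)$ have one and the same direction at
$W$. We say that they are small for $\delta$ at $W$. We apply this to two kinds of
degrees.

\begin{itemize}
\item Let $c\in G$, and let $\delta_c(F)$ be the total degree of $c^{-1}(F)$. It is
nontrivial on $W$. Some components of $c$ are not in $W$, and these are small for
$\delta_c$. We denote their direction by $\dir_W(c)$.
\item Let $W'\neq W$ be a fibration. By Lemma~\ref{lem:basis}(3), neither of $W$ and
$W'$ contains the other. So $\nu_{W'}$ is nontrivial on $W$, and the set
$W'\setminus W$ is nonempty. Its elements are small for $\nu_{W'}$, and we denote
their direction by $\dir_W(W')$.
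\end{itemize}

Consider two objects, each of them being an element of $G$ or a fibration different
from $W$. We say that $W$ \textbf{separates} them if $\dir_W$ takes different values
on them. All these notions are equivariant under $G$, which acts on itself by left
multiplication.

For $c\in G$, let $\nu_W(c)$ be the maximum of $\nu_W$ on the components of $c$. By
Lemma~\ref{lem:basis}(4),
\begin{equation}\label{eq:four}
\nu_W(c)\geq 4,\qquad\text{with equality if } W=c(B).
\end{equation}

\begin{lem}\label{lem:cross}
Let $W\neq W'$ be two fibrations and let $c\in G$.
\begin{enumerate}
\item If $\nu_{W'}(c)\leq\nu_W(c)$, then $\dir_W(c)=\dir_W(W')$. This holds in
particular if $W'=c(B)$.
\item If $\dir_W(c)\neq\dir_W(W')$, then $\nu_W(c)<\nu_{W'}(c)$ and
$\dir_{W'}(c)=\dir_{W'}(W)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) A component $F$ of $c$ with $\nu_W(F)=\nu_W(c)$ is small at $W$ both for
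$\delta_c$ and for $\nu_{W'}$. The last assertion comes from \eqref{eq:four}.

(2) The inequality follows from (1). We then apply (1) with $W$ and $W'$ exchanged.
\end{proof}

\begin{lem}\label{lem:finite}
Two elements $c,c'\in G$ are separated by at most $\deg(c^{-1}c')$ fibrations.
\end{lem}

\begin{proof}
Assume that $W$ separates $c$ and $c'$, and let $F$ be a component of $c'$ with
$\nu_W(F)=\nu_W(c')$. Then $F$ is not small for $\delta_c$ at $W$, so
\[
0<\nu_W(c')<\delta_c(F)\leq\deg(c^{-1}c').
\]
It remains to see that two distinct separating fibrations $W,W'$ cannot satisfy
$\nu_W(c')=\nu_{W'}(c')$. By symmetry we may assume $\nu_{W'}(c)\leq\nu_W(c)$. Then
Lemma~\ref{lem:cross}(1) would give $\dir_W(c)=\dir_W(W')=\dir_W(c')$, a
contradiction.
\end{proof}

\begin{lem}\label{lem:tame}
If $c\in G$ and if $g$ is tame, no fibration separates $c$ and $cg$.
\end{lem}

\begin{proof}
It is enough to treat the case where $g$ has degree $1$ or is elementary. In the first
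case set $\delta=\delta_c$. In the second case let $\delta(F)$ be the degree in $x_1$
of $c^{-1}(F)$. In both cases $\delta\leq 1$ on all the components of $c$ and of $cg$.
So the result follows from Proposition~\ref{prop:roots}, provided that $\delta$ is
nontrivial on every fibration $W$.

This is clear for $\delta_c$. If it fails in the second case, then
$W\subset c(k[x_2,\dots,x_n])$, and this is an equality by
Lemma~\ref{lem:basis}(3). Thus $R=W[c(x_1)]$. After localization at
$W\setminus\{0\}$, the ring $R$ becomes a polynomial ring in one variable over a
field, with degree $\nu_W$, and $c(x_1)$ generates it. Hence $\nu_W(c)=1$, which
contradicts \eqref{eq:four}.
\end{proof}

\subsection{Construction of the tree}

Two distinct fibrations are \textbf{adjacent} if no fibration separates them. Let $s$
be a direction at $W$. We denote by $C(W,s)$ the set formed by $W$ and by the
fibrations $W'$ adjacent to $W$ such that $\dir_W(W')=s$. If this set is not reduced
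to $W$, we call it a \textbf{chamber}.

\begin{lem}\label{lem:chamber}
If $W'\in C(W,s)$ and $W'\neq W$, then $C(W,s)=C(W',s')$, where $s'=\dir_{W'}(W)$.
\end{lem}

\begin{proof}
Let $W''$ be a third element of $C(W,s)$. The fibration $W$ does not separate $W'$ and
$W''$. Any fibration $U\notin\{W,W',W''\}$ satisfies
$\dir_U(W')=\dir_U(W)=\dir_U(W'')$. So $W'$ and $W''$ are adjacent. Moreover
$\dir_{W'}(W'')=s'$, since $W'$ does not separate $W$ and $W''$. This proves
$C(W,s)\subset C(W',s')$, and the other inclusion follows by symmetry.
\end{proof}

Let $\T$ be the bipartite graph whose vertices are the fibrations and the chambers,
with an edge between $W$ and $C$ when $W\in C$. The group $G$ acts on $\T$ and
preserves the two types of vertices. By Lemma~\ref{lem:chamber}, the neighbors of $W$
are the chambers of the form $C(W,s)$. So each edge at $W$ has a direction, and
different edges at $W$ have different directions.

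\begin{prop}\label{prop:tree}
The graph $\T$ is a tree. For $g\in G$, the distance from $B$ to $g(B)$ is at most
$2\deg g+2$.
\end{prop}

\begin{proof}
Consider a path without backtracking
\[
W_0-C_1-W_1-\dots-C_r-W_r,\qquad r\geq 1.
\]
For $0<i<r$ we have $\dir_{W_i}(W_{i-1})\neq\dir_{W_i}(W_{i+1})$. Choose $c\in G$ with
$c(B)=W_0$. We claim that
\begin{equation}\label{eq:path}
\dir_{W_i}(c)=\dir_{W_i}(W_{i-1})\qquad\text{for } 1\leq i\leq r.
\end{equation}
For $i=1$ this is Lemma~\ref{lem:cross}(1). If it holds for some $i<r$, then
Lemma~\ref{lem:cross}(2), applied to $W_i$ and $W_{i+1}$, gives it for $i+1$, together
with the inequality $\nu_{W_i}(c)<\nu_{W_{i+1}}(c)$. Therefore
\[
4=\nu_{W_0}(c)\leq\nu_{W_1}(c)<\dots<\nu_{W_r}(c).
\]
It follows that the $W_i$ are pairwise distinct, and that $\T$ has no circuit.

Now let $W=c(B)$ and $W'=c'(B)$ be distinct fibrations. By
Lemmas~\ref{lem:cross}(1) and~\ref{lem:finite}, they are separated by a finite number
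of fibrations. We prove by induction on this number that they are joined by a path. If
it is zero, they lie in a common chamber. Otherwise, let $U$ separate them.

Let $U'$ be a fibration that separates $W$ and $U$. Then
$\dir_{U'}(c)\neq\dir_{U'}(U)$, so $\dir_U(U')=\dir_U(c)$ by
Lemma~\ref{lem:cross}(2). Hence $\dir_U(c')\neq\dir_U(U')$, and the same lemma gives
\[
\nu_U(c')<\nu_{U'}(c'),\qquad \dir_{U'}(c')=\dir_{U'}(U).
\]
By \eqref{eq:four}, the inequality shows that $U'\neq W'$. The equality then shows that
$U'$ separates $W$ and $W'$. Since $U'\neq U$, the pair $W,U$ is separated by fewer
fibrations than the pair $W,W'$. By symmetry, so is the pair $U,W'$. The induction
hypothesis applies to both pairs, and $\T$ is connected.

Finally, suppose that the path considered at the beginning goes from $B$ to $g(B)$. By
\eqref{eq:path}, applied from both ends, each of $W_1,\dots,W_{r-1}$ separates $\id$
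and $g$. Lemma~\ref{lem:finite} gives $r-1\leq\deg g$.
\end{proof}

\subsection{The colors}

We first check that every direction is the direction of an edge.

\begin{lem}\label{lem:edge}
For each $w\in\Sigma$ there exists a unipotent element $c\in G$ such that $c(B)$ is
adjacent to $B$ and
\[
\dir_B(c(B))=\dir_B(c^{-1}(B))=w .
\]
\end{lem}

\begin{proof}
Represent $w$ by an element of $K[u]$, and choose $d\in A\setminus\{0\}$ with
$dw\in B$. Set $v=d(y-w)\in R$, so that $K[x,y]=K[u,v]$, and consider the derivation
of $R$
\[
D_v=\frac{\partial v}{\partial y}\frac{\partial}{\partial x}
-\frac{\partial v}{\partial x}\frac{\partial}{\partial y},
\]
where the partial derivatives are taken in the variables $(z_1,\dots,z_m,x,y)$. It
kills $A$ and $v$, and $D_v(u)=D(v)=dP$. Hence $vD_v$ is locally nilpotent. The
automorphism $c=\exp(vD_v)$ fixes $A$ pointwise, and
\[
c^{\pm1}(u)=u\pm dPv .
\]
This polynomial belongs to $c^{\pm1}(B)\setminus B$, and its only root is
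$w\mp u/(d^2P)$, which lies in the disc of $w$. So $c^{\pm 1}(B)\neq B$ and
$\dir_B(c^{\pm1}(B))=w$.

Let $W$ be a fibration different from $B$ and from $c(B)$. If some $z_i$ is not in
$W$, then $\dir_W(B)$ and $\dir_W(c(B))$ are both equal to the direction of $z_i$ at
$W$. Otherwise $A\subset W$. Since $W$ contains neither $B=A[u]$ nor $c(B)=A[c(u)]$,
it contains neither $u$ nor $c(u)$. Let $\delta$ be the total degree in $u,v$ over
$K$, which is admissible by Example~\ref{exple:degrees}. It is positive on
$R\setminus A$, hence nontrivial on $W$. As $\delta(u)=\delta(c(u))=1$, the polynomials
$u$ and $c(u)$ are small for $\delta$ at $W$. So they have the same direction, and
again $\dir_W(B)=\dir_W(c(B))$.
\end{proof}

\begin{defi}
The \textbf{color} of an edge of $\T$ is its orbit under $G$.
\end{defi}

The group $G$ is transitive on the fibrations, and by Lemma~\ref{lem:edge} the edges
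at $B$ are in $H$-equivariant bijection with $\Sigma$. So the colors correspond to the
orbits of $H$ in $\Sigma$. We denote by $[w]$ the color of $w\in\Sigma$.

\begin{lem}\label{lem:colors}
For $\lambda\in k$, let $w_\lambda=u^{25}/(z_1-\lambda)$. The colors $[w_\lambda]$ are
pairwise distinct, and they are distinct from $[0]$.
\end{lem}

\begin{proof}
The coefficient of $u^{25}$ is well defined on $\Sigma$. By \eqref{eq:action}, on the
orbit of $w_\lambda$ it is congruent to $1/(z_1-\lambda)$ modulo $A$, and on the orbit
of $0$ it lies in $A$.
\end{proof}

\section{The proof of Theorem \ref{thm1}}\label{sec:proof1}

\subsection{Twists}

Let $\mu$ be any map from the set of colors to $k$. For an edge $\epsilon$ of $\T$, we
write $\mu(\epsilon)$ for the value of $\mu$ on the color of $\epsilon$. If $W$ is the
fibration at one end of $\epsilon$, we set
\[
t_\epsilon=\exp\bigl(\mu(\epsilon)D_W\bigr)\in G .
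\]
Then $t_{g\epsilon}=g\,t_\epsilon\,g^{-1}$ for all $g\in G$. Recall that $D_W$ is well
defined, and not only up to a scalar, because the pair $(P,Q)$ is general.

To a path of $\T$ we associate a product with one factor for each edge, written from
left to right in the order of the path. The factor is $t_\epsilon$ if $\epsilon$ is
traversed from the fibration to the chamber, and $t_\epsilon^{-1}$ otherwise. A
backtrack does not change the product. As $\T$ is a tree, the product depends only on
the initial and terminal vertices $p$ and $p'$, and we denote it by $M(p,p')$. We have
\[
M(p,p')M(p',p'')=M(p,p''),\qquad M(gp,gp')=g\,M(p,p')\,g^{-1}.
\]
We define
\[
\theta_\mu(g)=M(B,g(B))\,g .
\]

\begin{prop}\label{prop:twist}
The map $\theta_\mu$ is an automorphism of $G$, and
$\theta_{\mu'}\circ\theta_\mu=\theta_{\mu+\mu'}$ for all $\mu,\mu'$. Furthermore:
\begin{enumerate}
\item if $g$ fixes a vertex $p$, then $\theta_\mu(g)=M(B,p)\,g\,M(B,p)^{-1}$;
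\item if $g(B)$ is adjacent to $B$, and if $w=\dir_B(g(B))$ and
$w'=\dir_B(g^{-1}(B))$, then
\[
\theta_\mu(g)=\zeta^{\mu([w])}\;g\;\zeta^{-\mu([w'])}.
\]
\end{enumerate}
\end{prop}

\begin{proof}
The map $\theta_\mu$ is a homomorphism, since
\[
\theta_\mu(gg')=M(B,g(B))\,M(g(B),gg'(B))\,gg'
=M(B,g(B))\,g\,M(B,g'(B))\,g'.
\]
If $g$ fixes $p$, then $M(p,g(B))=g\,M(p,B)\,g^{-1}$, and this gives (1). In particular
$\theta_\mu$ is the identity on $H$.

In the situation of (2) we have a path $B-C-g(B)$. Its first edge has color $[w]$. The
element $g^{-1}$ sends its second edge to the edge at $B$ with direction $w'$, so this
second edge has color $[w']$. Thus
$M(B,g(B))=\zeta^{\mu([w])}\cdot g\,\zeta^{-\mu([w'])}g^{-1}$, which gives (2).

For such a $g$, set $g_1=\theta_\mu(g)$. Since the translations belong to $H$, the path
from $B$ to $g_1(B)$ is the image of $B-C-g(B)$ under $\zeta^{\mu([w])}$. So it has two
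edges, again of colors $[w]$ and $[w']$. Applying (2) to $g_1$, we obtain
$\theta_{\mu'}(\theta_\mu(g))=\theta_{\mu+\mu'}(g)$.

As $\T$ is connected and $G$ is transitive on the fibrations, $G$ is generated by $H$
and by the elements $g$ such that $g(B)$ is adjacent to $B$. The homomorphisms
$\theta_{\mu'}\circ\theta_\mu$ and $\theta_{\mu+\mu'}$ agree on these generators, so
they are equal. Since $\theta_0=\id$, the map $\theta_{-\mu}$ is the inverse of
$\theta_\mu$.
\end{proof}

\subsection{Twists are not standard}

\begin{lem}\label{lem:standard}
A standard automorphism of $G$ which fixes all the elements of degree $1$ and Jacobian
determinant $1$ is the identity.
\end{lem}

\begin{proof}
It is the conjugation by a ring automorphism $\varphi$ of $R$ that commutes with all
these elements. Fix an index $i$. The maps that add constants to the variables other
than $x_i$ have $k[x_i]$ as their ring of invariants, so $\varphi(x_i)=f(x_i)$ for some
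polynomial $f$ in one variable. Commutation with $x_i\mapsto x_i+\lambda$ gives
$f(x_i+\lambda)=f(x_i)+\varphi(\lambda)$. For $\lambda=1$ we get
$\varphi(x_i)=x_i+\gamma_i$ with $\gamma_i\in k$, and then $\varphi(\lambda)=\lambda$
for all $\lambda\in k$. Finally, commutation with $x_l\mapsto x_l+x_i$, where
$l\neq i$, gives $\gamma_i=0$.
\end{proof}

By Lemma~\ref{lem:colors} there is more than one color. So Theorem~\ref{thm1} is a
consequence of Lemma~\ref{lem:standard} and of the following more precise statement.

\begin{thm}\label{thm:A}
Let $\mu$ be a nonzero map from the set of colors to $k$, with $\mu([0])=0$. Then
$\theta_\mu$ fixes every tame element, and it moves some unipotent element.
\end{thm}

\begin{proof}
Let $g$ be tame. If $g\in H$, then $\theta_\mu(g)=g$. Otherwise $g(B)$ is adjacent to
$B$, by Lemmas~\ref{lem:cross}(1) and~\ref{lem:tame}. The same lemmas give
\[
\dir_B(g^{\pm1}(B))=\dir_B(g^{\pm1})=\dir_B(\id).
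\]
This direction is $0$, because $y$ is a component of the identity. So
$\theta_\mu(g)=g$ by Proposition~\ref{prop:twist}(2).

Now choose $w\in\Sigma$ with $t=\mu([w])\neq 0$, and let $c$ be the unipotent element
given by Lemma~\ref{lem:edge}. By Proposition~\ref{prop:twist}(2),
\begin{equation}\label{eq:moved}
\theta_\mu(c)=\zeta^t\,c\,\zeta^{-t}.
\end{equation}
If $c$ commuted with $\zeta^t$, it would preserve the ring of invariants of $\zeta^t$,
which is $B$. But $c(B)\neq B$, so $\theta_\mu(c)\neq c$.
\end{proof}

\section{The proof of Theorem \ref{thm2}}\label{sec:proof2}

By Lemma~\ref{lem:colors}, we can regard $\mu\in k^k$ as a map on the set of colors,
with value $\mu(\lambda)$ on $[w_\lambda]$ and value $0$ on all other colors,
including $[0]$. The map $\mu\mapsto\theta_\mu$ is a homomorphism by
Proposition~\ref{prop:twist}, and it is injective by Theorem~\ref{thm:A}.

(1) The tame elements are fixed, by Theorem~\ref{thm:A}. For any $g\in G$, the element
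$\theta_\mu(g)g^{-1}=M(B,g(B))$ is a product of unipotent elements, so it has Jacobian
determinant $1$.

(2) Let $\Gamma\subset G$ be a subgroup of bounded degree. By
Proposition~\ref{prop:tree}, the orbit of the vertex $B$ under $\Gamma$ is bounded. A
group that acts on a tree without inversion, and that has a bounded orbit, fixes a
vertex \cite[Chap.~I, \S 4.3, Prop.~19]{Se}. So $\Gamma$ fixes some vertex $p$ of
$\T$. By Proposition~\ref{prop:twist}(1), $\theta_\mu$ agrees on $\Gamma$ with the
conjugation by $M(B,p)$.

(3) Let $\mu\neq 0$. By Theorem~\ref{thm:A}, $\theta_\mu$ moves a unipotent element
$c$. A standard automorphism that agrees with $\theta_\mu$ on the elements of Jacobian
determinant $1$ would be the identity by Lemma~\ref{lem:standard}, and it would also
move $c$. So there is none.

It follows that the $\theta_\mu$ lie in pairwise distinct cosets of the group of
standard automorphisms. The index of this group is therefore at least
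$|k^k|=2^{|k|}$. It is at most $2^{|k|}$, because $|G|=|k|$. \qed

\section{The remaining cases}\label{sec:remaining}

\subsection{Dimension two}

The theorem of D\'eserti shows that no such twist exists for $n=2$ and $k=\C$, and one
can see where the construction stops. There is no variable $z_i$, so $P$ is constant
and $u$ is a coordinate. The stabilizer of $k[u]$ is then conjugate to the triangular
group. It multiplies $D$ by arbitrary nonzero scalars, and it is transitive on the
edges at its vertex in the Bass--Serre tree. Thus both Lemma~\ref{lem:stab} and
Lemma~\ref{lem:colors} fail.

\subsection{Two questions left open}

The proof uses the characteristic zero assumption in an essential way, in
Lemma~\ref{lem:e} and in Proposition~\ref{prop:roots}. We make no claim in positive
characteristic. We also do not determine the whole group $\Aut(G)$. In particular, we
do not know whether every automorphism of $G$ that fixes the tame elements restricts to
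a conjugation on each algebraic subgroup.

\section*{Annex: explicit examples}

\subsection*{A. General pairs}

\begin{lem}\label{lem:rigid}
For $i\geq 1$, the set $S_i=\{0,1,\dots,i+1\}\cup\{i+3\}$ is rigid. Hence these sets,
together with $Q=y^4+y^2+y$, define a general pair for every $n\geq 3$.
\end{lem}

\begin{proof}
An affine bijection that preserves $S_i$ sends $0$ and $1$ to integers, so it has
rational coefficients and it is monotone on $\Q$. If it is increasing, it fixes $S_i$
pointwise and is the identity. If it is decreasing, it exchanges $0$ and $i+3$, so it
is $\lambda\mapsto i+3-\lambda$. This map sends $1$ to $i+2$, which is not in $S_i$.
Finally $|S_i|=i+3$, so the condition on cardinalities in
Definition~\ref{def:general} holds.
\end{proof}

\subsection*{B. A twist in dimension three}

Take $n=3$ and the general pair of Lemma~\ref{lem:rigid}. Then $S_1=\{0,1,2,4\}$, and
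$P$ and $u$ are as in Example~\ref{exple:intro}. Let $\mu$ be equal to $1$ on the
color of $w_0=u^{25}/z$, and to $0$ on the other colors. By Lemma~\ref{lem:colors} and
Theorem~\ref{thm:A}, $\theta_\mu$ fixes every tame element.

The proof of Lemma~\ref{lem:edge}, with $w=w_0$ and $d=z$, gives $v=zy-u^{25}$ and
$c=\exp(vD_v)$. On $K[u,v]$ we have $D_v=zP\,\partial/\partial u$, while the
translation $\zeta^1$ fixes $u$ and sends $v$ to $v+zP$. So $\zeta^1$ commutes with
$D_v$, and \eqref{eq:moved} becomes
\[
\theta_\mu\bigl(\exp(vD_v)\bigr)=\exp\bigl((v+zP)D_v\bigr).
\]

\end{document}
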